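\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Open problem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathfrak{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Arch}{\mathrm{Arch}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|_{\infty}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\begin{document}

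\title[On the universality of the Archimedean limit]{On the universality of the Archimedean limit for random reduced words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly random $n$-element sorting network deviates macroscopically from its Archimedean limit with probability at most $e^{-cn^2}$. The order of the exponent is optimal. We deduce that the same limit governs random reduced words of the longest element in types $B$ and $D$, random involution words of the reverse permutation, and random reduced words of any permutation with $\binom n2-o(n^2)$ inversions. In type $B$ we obtain the great circle theorem, uniformly over all trajectories. We also prove a law of large numbers for the reduced words of vexillary permutations without long decreasing subsequences. The main tool is an isoperimetric inequality for subspaces of irreducible representations of the symmetric group.
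\end{abstract}

\maketitle

\section{Introduction}

An $n$-element sorting network is a shortest sequence of adjacent transpositions that turns $12\dots n$ into $n\dots21$, that is, a reduced word of the reverse permutation. Angel, Holroyd, Romik and Vir\'ag~\cite{AHRV} conjectured that in a large uniformly random sorting network the elements move along sine curves, the intermediate permutation matrices fill ellipses, and the whole network stays near a great circle on the sphere circumscribed about the permutahedron. This picture is called the \emph{Archimedean limit}. Dauvergne~\cite{Dau} proved it, building on the local limit of~\cite{ADHV,GR} and on~\cite{DV}. Kotowski and Vir\'ag~\cite{KV} obtained the same limit for relaxed networks, which need not be reduced. Linusson, Potka and Sulzgruber~\cite{LPS} found a different limit for the networks all of whose intermediate permutations avoid $132$.

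It is therefore natural to ask which families of reduced words have the Archimedean limit, and whether other families have a deterministic shape at all. Dauvergne~\cite[Sec.~1]{Dau} names three open cases: the longest element in type $B$, involution words, and vexillary permutations. In type $B$, Kubota, Sadahiro and Ueda~\cite{KSU} have since found the limit law of a single letter and observed sine curves in simulations. Random involution words, proposed by Marberg~\cite{Mar}, lack the stationarity in time on which the proof in~\cite{Dau} depends, and so do the reduced words of a general vexillary permutation. We obtain results in all three cases.

\smallskip
Our starting point, in Section~\ref{S:subspaces}, is a statement about an irreducible representation of $\S_\ell$. If two subspaces remain orthogonal whenever one of them is moved by at most $2d$ transpositions, then the product of their relative dimensions is at most $\ell e^{-d^2/\ell}$ (Theorem~\ref{blowup}). This is an analogue of the blowing-up lemma for product measures~\cite{AGK}. Its proof adapts the polynomial method for quantum product states, as used by Anshu and Metger~\cite{AM} and by Beigi and Tomamichel~\cite{BT}. In our setting the Jucys--Murphy elements replace the tensor factors.

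\smallskip
The reduced words of a vexillary permutation index a basis of such a representation~\cite{Kra95,FGRS}. In Section~\ref{S:vex} this gives a concentration inequality for every vexillary permutation (Theorem~\ref{key}). If the permutation has no decreasing subsequence longer than $q$, it follows that the trajectories in a random reduced word are deterministic up to an average error of $O(n^{1/2}q^{3/4}\log^{1/4}n)$ positions (Theorem~\ref{lln}). To our knowledge, laws of large numbers were previously available only for the reverse permutation and for $321$-avoiding permutations, whose reduced words are Young tableaux in disguise~\cite{Bia,PR}. We do not identify the deterministic trajectories in general.

\smallskip
Section~\ref{S:arch} contains the main result, Theorem~\ref{main}. With $\dev(w)$ denoting the distance of a sorting network $w$ from the Archimedean limit, it states that
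\begin{equation*}
\P\big(\dev(w)>\epsilon\big)\leq e^{-c(\epsilon)n^2}
\end{equation*}
for all large $n$. Hence \emph{every} family that contains a fraction $e^{-o(n^2)}$ of all sorting networks has the Archimedean limit. The $132$-avoiding networks of~\cite{LPS} show that this threshold is sharp. We use Dauvergne's theorem to identify the limit and do not reprove it.

\smallskip
With a bound of this strength, the Archimedean limit can be transferred to other models by counting up to factors $e^{o(n^2)}$. We do so for permutations of nearly maximal length (Theorem~\ref{near}), for types $B$ and $D$ (Theorem~\ref{BD}), and for ordinary and fixed-point-free involution words (Theorem~\ref{inv}). These theorems control all but a vanishing fraction of the trajectories. In type $B$ we go on to control every trajectory (Theorem~\ref{uniformB}), which gives the full analogue of the sine curve and great circle theorems of~\cite{Dau}.

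\section{Background}\label{S:background}

We write $[n]=\{1,\dots,n\}$ and $N=\binom n2$, and $f_\lambda$ denotes the number of standard Young tableaux of shape $\lambda$. Standard facts on Coxeter groups and on Specht modules can be found in~\cite{BB} and~\cite{Sag}. Random words are always uniformly distributed.

\subsection{Reduced words}

Let $s_i=(i,i+1)$. Let $\cR(\tau)$ be the set of reduced words of $\tau\in\S_n$, and let $\cR_n=\cR(w_0)$, where $w_0=n\dots21$. The \emph{intermediate permutations} of a word $w=w_1\dots w_\ell$ are $\sigma_k=s_{w_1}\cdots s_{w_k}$. After $k$ steps the \emph{element} $a$ occupies the \emph{position} $\sigma_k^{-1}(a)$. In step $k$ the element $\alpha_k=\sigma_{k-1}(w_k)$ moves to the right and the element $\beta_k=\sigma_{k-1}(w_k+1)$ moves to the left. This defines two words $\alpha(w),\beta(w)\in[n]^\ell$. If $w\in\cR(\tau)$, then $k\mapsto(\alpha_k,\beta_k)$ is a bijection from $[\ell]$ to
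\begin{equation*}
\Inv(\tau)=\{(a,b):a<b,\ \tau^{-1}(a)>\tau^{-1}(b)\}.
\end{equation*}
We regard $\Inv(\tau)$ as a diagram with columns indexed by $a$ and rows indexed by $b$. Sorting its row lengths gives a partition $\lambda(\tau)$. A permutation is \emph{vexillary} if it avoids $2143$.

\begin{thm}[{\cite{Sta,EG}, \cite[Ch.~I]{Mac}}]\label{stanley}
Every permutation satisfies $\abs{\cR(\tau)}\geq f_{\lambda(\tau)}$. If $\tau$ is vexillary, then equality holds, and $\Inv(\tau)$ becomes the Young diagram of $\lambda(\tau)$ after a permutation of its rows and of its columns.
\end{thm}

By the hook-length formula, every $\tau\in\S_n$ of length $\ell$ therefore satisfies
\begin{equation}\label{eq:lower}
\abs{\cR(\tau)}\geq \ell!/(2n)^\ell,
\end{equation}
and Stirling's formula gives
\begin{equation}\label{eq:count}
\abs{\cR_n}=(\kappa n)^{n^2/2}e^{O(n\log n)},\qquad
f_{(n^n)}=(\kappa n)^{n^2}e^{O(n\log n)},\qquad \kappa=\sqrt e/4 .
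\end{equation}
The map $w_1\dots w_N\mapsto w_2\dots w_N(n-w_1)$ permutes $\cR_n$. Random sorting networks are therefore \emph{stationary}: for $j\leq k$ the permutation $\sigma_j^{-1}\sigma_k$ has the same law as $\sigma_{k-j}$, see~\cite{AHRV}.

\subsection{The Archimedean limit}

Let $\Arch$ be the probability measure on the closed unit disc $\D$ with density $(2\pi)^{-1}(1-\abs z^2)^{-1/2}$. It is invariant under rotations. To $z=(u,v)\in\D$ we attach the sine curve
\begin{equation*}
A_z(t)=u\cos\pi t+v\sin\pi t .
\end{equation*}
Let $Z$ have law $\Arch$. Then $A_Z(t)$ is uniform on $[-1,1]$, and the law $\Arch_t$ of $(A_Z(s),A_Z(s+t))$ does not depend on $s$. Note that $\Arch_{1/2}=\Arch$. For $0<t<1$ the measure $\Arch_t$ is carried by the interior of an ellipse and has positive density there.

Fix a metric $\dist$ for weak convergence of probability measures on $[-1,1]^2$. For $\sigma\in\S_n$ let $\mu_\sigma$ be the uniform measure on the $n$ points $(2a/n-1,\,2\sigma^{-1}(a)/n-1)$. The following is the only result of~\cite{Dau} that we use.

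\begin{thm}[{\cite[Thm.~2]{Dau}}]\label{dauvergne}
Let $t\in[0,1]$. For a random $n$-element sorting network, $\mu_{\sigma_{\floor{tN}}}\to\Arch_t$ in probability as $n\to\infty$.
\end{thm}

The \emph{scaled trajectory} of $a$ in a word $w$ of length $\ell$ is $x_a(t)=2\sigma^{-1}_{\floor{t\ell}}(a)/n-1$, for $t\in[0,1]$. We define the \emph{deviation} of $w$ by
\begin{equation}\label{eq:dev}
\dev(w)=\min_{z_1,\dots,z_n\in\D}\bigg[\frac1n\sum_{a}\norm{x_a-A_{z_a}}+\dist\Big(\frac1n\sum_a\delta_{z_a},\Arch\Big)\bigg].
\end{equation}
Thus $\dev(w)\to0$ along a sequence of words if and only if all but $o(n)$ trajectories are uniformly within $o(1)$ of sine curves whose parameters are asymptotically distributed according to $\Arch$. In that case $\mu_{\sigma_{\floor{t\ell}}}\to\Arch_t$ for every $t$.

\section{Subspaces of irreducible representations}\label{S:subspaces}

We first need a polynomial of low degree that separates $0$ from $1,\dots,\ell$. Such polynomials are well known from~\cite{KLS,BCWZ}. The discrete Chebyshev polynomials give a convenient explicit version.

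\begin{lem}\label{poly}
For integers $0\leq d<\ell$ there is a real polynomial $p$ of degree at most $d$ with $p(0)=1$ and $p(j)^2\leq\ell e^{-d^2/\ell}$ for all $j\in[\ell]$.
\end{lem}

\begin{proof}
Let $Q(x)={}_3F_2(-d,d+1,-x;\,1,1-\ell;\,1)$ be the Hahn polynomial of degree $d$ for the uniform weight on $\{0,\dots,\ell-1\}$, and put $K=\prod_{i=1}^d(\ell+i)/(\ell-i)$. The Chu--Vandermonde identity and the norm formula in~\cite[Sec.~9.5]{KLSw} give
\begin{equation*}
Q(-1)=K\qquad\text{and}\qquad\sum_{x=0}^{\ell-1}Q(x)^2=\frac{\ell K}{2d+1}.
\end{equation*}
Hence $p(x)=Q(x-1)/K$ satisfies $p(0)=1$ and $p(j)^2\leq\ell/K$ for $j\in[\ell]$. Since $(\ell+i)/(\ell-i)\geq e^{2i/\ell}$, we have $K\geq e^{d^2/\ell}$.
\end{proof}

\begin{thm}\label{blowup}
Let $V$ be an irreducible unitary representation of $\S_\ell$ and let $0\leq d<\ell$ be an integer. Let $U,U'\subseteq V$ be subspaces such that $gU\perp U'$ for every product $g$ of at most $2d$ transpositions. Then
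\begin{equation*}
\frac{\dim U}{\dim V}\cdot\frac{\dim U'}{\dim V}\leq\ell e^{-d^2/\ell}.
\end{equation*}
\end{thm}

\begin{proof}
Put $\eta=(\ell e^{-d^2/\ell})^{1/2}$. In the group algebra consider
\begin{equation*}
Y_k=\frac1k\big(1+(1,k)+\dots+(k-1,k)\big)\quad(k\in[\ell]),\qquad E=\frac1{\ell!}\sum_{g\in\S_\ell}g .
\end{equation*}
The $Y_k$ commute and $Y_1\cdots Y_\ell=E$, see~\cite{Juc}. As $E$ is idempotent, also $E=Y_1^2\cdots Y_\ell^2$. In any unitary representation $Y_k$ is an average of self-adjoint unitary operators, so $Y_k^2$ is self-adjoint with spectrum in $[0,1]$.

Take $p$ from Lemma~\ref{poly}. Let $P(y_1,\dots,y_\ell)$ be the multilinear polynomial that agrees with $p(\ell-y_1-\dots-y_\ell)$ on $\{0,1\}^\ell$. Its degree is at most $d$. The multilinear polynomial $P-y_1\cdots y_\ell$ has absolute value at most $\eta$ on $\{0,1\}^\ell$, and hence on $[0,1]^\ell$. Set
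\begin{equation*}
E'=P(Y_1^2,\dots,Y_\ell^2).
\end{equation*}
By simultaneous diagonalisation, $E'-E$ has operator norm at most $\eta$ in every unitary representation. Moreover $E'$ is a linear combination of products of at most $2d$ transpositions.

Now let $\S_\ell$ act on $\operatorname{End}(V)$ by conjugation. This action is unitary for the Hilbert--Schmidt inner product. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $U$ and $U'$. Since $g\cdot\Pi$ is the projection onto $gU$, the hypothesis gives $\langle E'\cdot\Pi,\Pi'\rangle=0$. By Schur's lemma, $E\cdot\Pi$ is the scalar $\dim U/\dim V$. Therefore
\begin{equation*}
\frac{\dim U\dim U'}{\dim V}=\big\langle(E-E')\cdot\Pi,\Pi'\big\rangle\leq\eta\sqrt{\dim U\dim U'},
\end{equation*}
which is the claim.
\end{proof}

\section{Vexillary permutations}\label{S:vex}

In this section $\tau\in\S_n$ is a vexillary permutation of length $\ell\geq1$. Fix an enumeration of $\Inv(\tau)$. For $\alpha,\beta\in[n]^\ell$ let $M(\alpha,\beta)$ be the sign of the map $k\mapsto(\alpha_k,\beta_k)$ if this map is a bijection $[\ell]\to\Inv(\tau)$, and let $M(\alpha,\beta)=0$ otherwise.

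The group $\S_\ell$ acts on $[n]^\ell$ by permuting coordinates, and hence unitarily on the functions $[n]^\ell\to\C$. Let $V$ be the span of the functions $v_\alpha=M(\alpha,\cdot)$. From $M(g\alpha,g\beta)=\sgn(g)M(\alpha,\beta)$ we get
\begin{equation}\label{eq:action}
gv_\alpha=\sgn(g)\,v_{g\alpha}.
\end{equation}
A pair $(\alpha,\beta)$ with $M(\alpha,\beta)\neq0$ is a filling of the diagram $\Inv(\tau)$ with $1,\dots,\ell$. The word $\beta$ is its tabloid, the stabiliser of $\alpha$ is its column group, and $v_\alpha$ is its polytabloid up to sign. By Theorem~\ref{stanley}, $V$ is the Specht module of shape $\lambda(\tau)$. In particular
\begin{equation}\label{eq:irreducible}
V\text{ is irreducible and }\dim V=\abs{\cR(\tau)}.
\end{equation}
The next lemma is a form of the basis theorem of~\cite{Kra95,FGRS}.

\begin{lem}\label{triangular}
The matrix $\big(M(\alpha(w),\beta(w'))\big)_{w,w'\in\cR(\tau)}$ is invertible.
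\end{lem}

\begin{proof}
The diagonal entries are $\pm1$. Suppose that $w\neq w'$ and $M(\alpha(w),\beta(w'))\neq0$. Let $k$ be the first index with $w_k\neq w'_k$, and let $\sigma$ be the common permutation after $k-1$ steps. The first $k-1$ pairs $(\alpha_j(w),\beta_j(w'))$ form $\Inv(\sigma)$. So the next pair $(\sigma(w_k),\sigma(w'_k+1))$ lies in $\Inv(\tau)\setminus\Inv(\sigma)$. Its first member is thus the smaller one and stands further left in $\sigma$, which means $w_k<w'_k+1$. Hence the matrix is triangular in the lexicographic order.
\end{proof}

For $X,Y\subseteq[n]$ and $0\leq k\leq\ell$ put
\begin{equation*}
r_k(X;w)=\abs{\{j\leq k:\alpha_j(w)\in X\}},\qquad
l_k(Y;w)=\abs{\{j\leq k:\beta_j(w)\in Y\}}.
\end{equation*}
These count the steps to the right made by elements of $X$ and the steps to the left made by elements of $Y$. Let $e(X,Y)=\abs{\Inv(\tau)\cap(X\times Y)}$ and
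\begin{equation*}
\Gamma_k(X,Y;w,w')=r_k(X;w)+l_k(Y;w')-k-e(X,Y).
\end{equation*}
By inclusion--exclusion, $\Gamma_k(X,Y;w,w)\leq0$. This is the easy half of the Gale--Ryser criterion for the row and column sums of $\Inv(\sigma_k)$. We show that it remains nearly true when the two counts are taken from independent words.

\begin{thm}\label{key}
Let $\tau$ be vexillary of length $\ell\geq1$, and let $w,w'$ be independent random reduced words of $\tau$. For all $X,Y\subseteq[n]$, all $0\leq k\leq\ell$ and all integers $d\geq0$,
\begin{equation*}
\P\big(\Gamma_k(X,Y;w,w')>2d\big)\leq\ell(\ell+1)e^{-d^2/\ell}.
\end{equation*}
\end{thm}

\begin{proof}
Since $\Gamma_k\leq\ell$ we may assume $d<\ell$. Fix $x\in\{0,\dots,\ell\}$ and let
\begin{align*}
\cA&=\{w\in\cR(\tau):r_k(X;w)=x\},\\
\cB&=\{w'\in\cR(\tau):x+l_k(Y;w')>k+e(X,Y)+2d\}.
\end{align*}
Let $U$ be the span of the $v_{\alpha(w)}$ with $w\in\cA$. Let $v'_\beta$ be the orthogonal projection to $V$ of the indicator function of $\beta$, and let $U'$ be the span of the $v'_{\beta(w')}$ with $w'\in\cB$. Since $\langle v_\alpha,v'_\beta\rangle=M(\alpha,\beta)$, Lemma~\ref{triangular} shows that $\dim U=\abs\cA$ and $\dim U'=\abs\cB$.

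Let $w\in\cA$ and $w'\in\cB$, and let $g$ be a product of at most $2d$ transpositions. Write $\alpha=g\alpha(w)$ and $\beta=\beta(w')$. At least $x-2d$ of the first $k$ letters of $\alpha$ belong to $X$. So the number of $j\leq k$ with $(\alpha_j,\beta_j)\in X\times Y$ is at least
\begin{equation*}
x-2d+l_k(Y;w')-k>e(X,Y).
\end{equation*}
These pairs cannot be distinct members of $\Inv(\tau)$, and hence $M(\alpha,\beta)=0$. By~\eqref{eq:action} this proves $gU\perp U'$. Theorem~\ref{blowup} and~\eqref{eq:irreducible} now give $\P(w\in\cA,\,w'\in\cB)\leq\ell e^{-d^2/\ell}$. It remains to sum over $x$.
\end{proof}

We apply the theorem to the sets of elements on either side of a position. Let $w,w'\in\cR(\tau)$ have intermediate permutations $\sigma_k,\sigma'_k$. For fixed $k$ and for $m\in[n]$ put
\begin{equation*}
I_m=\{a:\sigma_k^{-1}(a)>m\},\qquad J_m=[n]\setminus I_m,
\end{equation*}
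and define $I'_m,J'_m$ from $\sigma'_k$ in the same way. Let $\nu(S)$ be the number of pairs $a<b$ in $S\subseteq[n]$ with $(a,b)\notin\Inv(\tau)$.

\begin{lem}\label{sum}
For all $k$ and $m$,
\begin{equation*}
\Gamma_k(I_m,J'_m;w,w')+\Gamma_k(I'_m,J_m;w',w)\geq\abs{I_m\setminus I'_m}+\nu(I_m\setminus I'_m)+\nu(I'_m\setminus I_m).
\end{equation*}
\end{lem}

\begin{proof}
We drop the index $m$. Let $c(X,Y)$ be the number of $(a,b)\in X\times Y$ with $a<b$. Every $(a,b)\in\Inv(\sigma_k)$ has $a\in I$ or $b\in J$, and every pair $a<b$ with both properties lies in $\Inv(\sigma_k)$. Hence $r_k(I;w)+l_k(J;w)=k+c(I,J)$, and likewise for $w'$. The left hand side in the lemma therefore equals
\begin{equation*}
c(I,J)+c(I',J')-e(I,J')-e(I',J).
\end{equation*}
Since $I\cap J'=I\setminus I'$, we have $e(I,J')\leq c(I,J')-\nu(I\setminus I')$, and symmetrically for $e(I',J)$. Finally $\chi=\mathbf 1_I-\mathbf 1_{I'}=\mathbf 1_{J'}-\mathbf 1_J$ has sum zero, so
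\begin{equation*}
c(I,J)+c(I',J')-c(I,J')-c(I',J)=-\sum_{a<b}\chi(a)\chi(b)=\frac12\sum_a\chi(a)^2=\abs{I\setminus I'}.\qedhere
\end{equation*}
\end{proof}

\begin{thm}\label{lln}
Let $\tau\in\S_n$ be vexillary with no decreasing subsequence longer than $q$, and let $d\geq0$ be an integer. There is a fixed word $w^*\in\cR(\tau)$, with intermediate permutations $\sigma^*_k$, such that a random $w\in\cR(\tau)$ satisfies
\begin{equation*}
\P\bigg(\max_k\frac1n\sum_{a}\abs{\sigma_k^{-1}(a)-(\sigma^*_k)^{-1}(a)}>4\sqrt{qd}\bigg)\leq(n+1)^{2q+6}e^{-2d^2/n^2}.
\end{equation*}
In particular, for a suitable $w^*$ the maximum is $O(n^{1/2}q^{3/4}\log^{1/4}n)$ with probability at least $1-n^{-10}$. This bound is $o(n)$ whenever $q^3\log n=o(n^2)$.
\end{thm}

\begin{proof}
By averaging it suffices to prove the inequality with an independent random word $w'$ in place of $w^*$. Split $\tau$ into at most $q$ increasing subsequences. Two elements of the same subsequence are never exchanged. Hence each of $I_m$ and $I'_m$ meets every subsequence in a final segment, and so belongs to a fixed family of at most $(n+1)^q$ sets. Apply Theorem~\ref{key} with a union bound over $k$, over pairs of such sets, and over the two orders of $w$ and $w'$. As $\ell\leq n^2/2$, we find that outside an event of probability $(n+1)^{2q+6}e^{-2d^2/n^2}$ both terms on the left of Lemma~\ref{sum} are at most $2d$, for all $k$ and $m$.

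Counting pairs within the subsequences gives $\nu(S)\geq\abs S^2/(2q)-\abs S/2$ for every $S$. Since $\abs{I_m\setminus I'_m}=\abs{I'_m\setminus I_m}$, Lemma~\ref{sum} yields $\abs{I_m\setminus I'_m}^2\leq4qd$. Therefore
\begin{equation*}
\sum_a\abs{\sigma_k^{-1}(a)-(\sigma'_k)^{-1}(a)}=2\sum_{m}\abs{I_m\setminus I'_m}\leq4n\sqrt{qd}.
\end{equation*}
For the last claims take $d=\lceil3n\sqrt{q\log(n+1)}\,\rceil$.
\end{proof}

The theorem applies, for example, when $\tau$ cuts $12\dots n$ into a bounded number of intervals and reverses the order of the intervals.

\begin{prob}
Do the scaled trajectories of $w^*$ converge when the relative lengths of the intervals converge? If so, what is the limit for three intervals?
\end{prob}

\section{Intermediate permutations and trajectories}\label{S:arch}

We now take $\tau=w_0$. Then $\nu$ vanishes, and we must use Theorem~\ref{key} for further choices of $Y$. For $\sigma\in\S_n$ let
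\begin{equation*}
F_\sigma(a,m)=\abs{\{b\leq a:\sigma^{-1}(b)\leq m\}}.
\end{equation*}
Up to scaling this is the distribution function of $\mu_\sigma$. The next lemma says that two such functions nearly agree at the points of the permutation matrix of one of them.

\begin{lem}\label{support}
Let $w,w'\in\cR_n$, fix $k$, and write $\sigma=\sigma_k$ and $\sigma'=\sigma'_k$. Suppose that
\begin{equation}\label{eq:hyp}
\Gamma_k(X,Y;w,w')\leq h\quad\text{and}\quad\Gamma_k(X,Y;w',w)\leq h\qquad\text{for all }X,Y\subseteq[n].
\end{equation}
Let $p_b$ be the position of $b$ in $\sigma'$ and put $\delta_b=\abs{F_\sigma(b-1,p_b)-F_{\sigma'}(b-1,p_b)}$. Then
\begin{equation*}
\sum_{b=1}^n\delta_b(\delta_b-1)\leq4nh .
\end{equation*}
\end{lem}

\begin{proof}
Put $\gamma_b(m)=F_\sigma(b-1,m)-F_{\sigma'}(b-1,p_b)$. We have
\begin{equation*}
l_k(\{b\};w')=b-1-F_{\sigma'}(b-1,p_b),\qquad e(I_m,\{b\})=b-1-F_\sigma(b-1,m),
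\end{equation*}
and therefore
\begin{equation*}
\Gamma_k(I_m,Y;w,w')=r_k(I_m;w)-k+\sum_{b\in Y}\gamma_b(m).
\end{equation*}
This is at most $h$ for $Y=\{b:\gamma_b(m)>0\}$. By Lemma~\ref{sum} and~\eqref{eq:hyp}, it is at least $-h$ for $Y=J'_m=\{b:p_b\leq m\}$. Subtracting, we obtain
\begin{equation}\label{eq:parts}
\sum_{b:\,p_b>m}\max\{\gamma_b(m),0\}+\sum_{b:\,p_b\leq m}\max\{-\gamma_b(m),0\}\leq2h .
\end{equation}

The function $\gamma_b$ increases in steps of $0$ or $1$, with $\gamma_b(0)\leq0\leq\gamma_b(n)$ and $\abs{\gamma_b(p_b)}=\delta_b$. If $\gamma_b(p_b)>0$, it takes each of the values $1,\dots,\delta_b-1$ at some $m$ with $1\leq m<p_b$. If $\gamma_b(p_b)<0$, it takes each of the values $-\delta_b,\dots,-1$ at some $m$ with $p_b\leq m\leq n$. So when~\eqref{eq:parts} is summed over $m\in[n]$, the element $b$ contributes at least $\delta_b(\delta_b-1)/2$.
\end{proof}

\begin{thm}\label{matrices}
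For all $t\in[0,1]$ and $\epsilon>0$ there is $c>0$ such that, for all large $n$, a random $n$-element sorting network satisfies
\begin{equation*}
\P\big(\dist(\mu_{\sigma_{\floor{tN}}},\Arch_t)>\epsilon\big)\leq e^{-cn^2}.
\end{equation*}
\end{thm}

\begin{proof}
We may assume $0<t<1$. Put $k=\floor{tN}$. We claim that there is $\eta>0$ with the following property for all large $n$: if $w,w'$ satisfy~\eqref{eq:hyp} with $h=\eta n^2$, and $\dist(\mu_{\sigma'_k},\Arch_t)\leq\eta$, then $\dist(\mu_{\sigma_k},\Arch_t)\leq\epsilon$.

If not, compactness gives a sequence of pairs $w,w'$ with $n\to\infty$ such that~\eqref{eq:hyp} holds with $h=o(n^2)$, while $\mu_{\sigma'_k}\to\Arch_t$ and $\mu_{\sigma_k}\to\mu\neq\Arch_t$. Let $G$ and $G_t$ be the distribution functions of $\mu$ and $\Arch_t$. Both measures have uniform marginals. Hence $G$ and $G_t$ are continuous, and they are the uniform limits of the scaled functions $F_{\sigma_k}$ and $F_{\sigma'_k}$. Dividing the conclusion of Lemma~\ref{support} by $n^3$ and letting $n\to\infty$, we get
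\begin{equation*}
\int(G-G_t)^2\,\mathrm d\Arch_t=0 .
\end{equation*}
So $G=G_t$ on the open elliptic region that carries $\Arch_t$. The two measures then agree on all small rectangles inside this region, and hence on all its Borel subsets. The region has mass $1$ under $\Arch_t$, so $\mu=\Arch_t$. This contradiction proves the claim.

Now let $w,w'$ be independent random sorting networks. By Theorem~\ref{dauvergne}, $\dist(\mu_{\sigma'_k},\Arch_t)\leq\eta$ with probability at least $1/2$ for large $n$. The claim and Theorem~\ref{key} with $d=\floor{\eta n^2/2}$ give
\begin{equation*}
\tfrac12\,\P\big(\dist(\mu_{\sigma_k},\Arch_t)>\epsilon\big)\leq\P\big(\text{\eqref{eq:hyp} fails}\big)\leq2\cdot4^nN(N+1)e^{-d^2/N}.\qedhere
\end{equation*}
\end{proof}

Stationarity turns this into our main result.

\begin{thm}\label{main}
For every $\epsilon>0$ there is $c>0$ such that, for all large $n$, a random $n$-element sorting network $w$ satisfies
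\begin{equation*}
\P\big(\dev(w)>\epsilon\big)\leq e^{-cn^2}.
\end{equation*}
\end{thm}

\begin{proof}
For $s<t$ in $[0,1]$ let $\mu_{s,t}$ be the uniform measure on the points $(x_a(s),x_a(t))$. Consider first a deterministic sequence of networks with $n\to\infty$ and $\mu_{s,t}\to\Arch_{t-s}$ for all rational $s<t$. We show that $\dev(w)\to0$.

Let $z_a$ be the point of $\D$ nearest to $(x_a(0),x_a(1/2))$. The empirical measure of the $z_a$ tends to $\Arch$. For rational $t$, the average over $a$ of
\begin{equation*}
\big(x_a(t)-x_a(0)\cos\pi t-x_a(1/2)\sin\pi t\big)^2
\end{equation*}
is determined by the laws at pairs of times. It therefore tends to the corresponding expectation for $A_Z$, which is $0$.

Fix an integer $K$, and call $a$ \emph{good} if $\abs{x_a-A_{z_a}}\leq1/K$ at all times $j/K$. All but $o(n)$ elements are good. If $a$ is good, the values of $x_a$ at the two ends of an interval $[j/K,(j+1)/K]$ differ by at most $6/K$. Two elements that are exchanged during this interval have opposite orders at its two ends. If both are good, their scaled positions at time $j/K$ therefore differ by at most $12/K$. It follows that a good element makes at most $12n/K+o(n)$ moves during the interval. Hence $\norm{x_a-A_{z_a}}\leq29/K+o(1)$ for all good $a$. As $K$ was arbitrary, $\dev(w)\to0$.

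By a diagonal argument there are thus $\eta>0$ and finitely many pairs $s<t$ such that, for large $n$, the inequalities $\dist(\mu_{s,t},\Arch_{t-s})\leq\eta$ for these pairs imply $\dev(w)\leq\epsilon$. By stationarity, $\mu_{s,t}$ has the law of $\mu_{\sigma_k}$ for some $k$ within $1$ of $\floor{(t-s)N}$. One step changes this measure by $o(1)$, so Theorem~\ref{matrices} applies to each pair.
\end{proof}

The exponent $n^2$ is optimal. The $132$-avoiding sorting networks are equinumerous with the shifted standard tableaux of staircase shape~\cite{FN,LPS}. There are at least $N!/(2n)^N$ of them, which is a fraction $e^{-O(n^2)}$ of $\cR_n$. Their deviation is bounded away from $0$, because a permutation $\sigma$ with $\mu_\sigma$ near $\Arch$ contains $132$.

At this speed the average in~\eqref{eq:dev} cannot be replaced by a maximum. A fraction $\abs{\cR_{n-1}}/\abs{\cR_n}=e^{-O(n\log n)}$ of all networks move the element $1$ to position $n$ in their first $n-1$ steps.

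We shall use Theorem~\ref{main} in the following form.

\begin{cor}\label{transfer}
Suppose that $\cA_n\subseteq\cR_n$ and $\abs{\cA_n}\geq e^{-o(n^2)}\abs{\cR_n}$ along a sequence $n\to\infty$. Then there are networks $g\in\cA_n$ with $\dev(g)\to0$ along this sequence.
\end{cor}

To prove a bound $e^{-cn^2}$ for an event $\cE$ in another model, we assume that no $c>0$ works. Then $\P(\cE)=e^{-o(n^2)}$ along a subsequence, and we build from $\cE$ a set of sorting networks to which Corollary~\ref{transfer} applies. Here is the simplest instance. The permutations in it need not be vexillary.

\begin{thm}\label{near}
Let $\tau_n\in\S_n$ have length $N-o(n^2)$, and let $w$ be a random reduced word of $\tau_n$. For every $\epsilon>0$ there is $c>0$ such that $\P(\dev(w)>\epsilon)\leq e^{-cn^2}$ for all large $n$.
\end{thm}

\begin{proof}
The permutation $\rho=\tau_n^{-1}w_0$ has length $d=o(n^2)$. By the subword property, every sorting network arises from a reduced word of $\tau_n$ by inserting $d$ letters. Hence $\abs{\cR_n}\leq\binom Ndn^d\abs{\cR(\tau_n)}$. With~\eqref{eq:lower} we get
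\begin{equation*}
\frac{\abs{\cR(\tau_n)}\abs{\cR(\rho)}}{\abs{\cR_n}}\geq\frac{(d!)^2}{(2n^2N)^d}\geq\Big(\frac d{en^2}\Big)^{2d}=e^{-o(n^2)}.
\end{equation*}
Suppose that $\cE=\{\dev>\epsilon\}$ has probability $e^{-o(n^2)}$ along a subsequence. Corollary~\ref{transfer} then gives $w\in\cE$ and $w'\in\cR(\rho)$ with $\dev(ww')\to0$. The trajectories of $w$ are those of $ww'$ up to a time change of size $o(1)$. So $\dev(w)\to0$, a contradiction.
\end{proof}

\section{Types $B$ and $D$}\label{S:BD}

The group $B_n$ rearranges the elements $-n,\dots,-1,1,\dots,n$, where $a$ starts in position $a$. The generator $s_0$ exchanges the positions $-1$ and $1$. For $i\geq1$ the generator $s_i$ exchanges the positions $i$ and $i+1$, and also $-i$ and $-i-1$. The longest element is $-\id$ and has length $n^2$. Each of its reduced words exchanges every two elements exactly once, and so contains the letter $0$ exactly $n$ times. Haiman~\cite{Hai} proved that there are $f_{(n^n)}$ such words.

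The subgroup $D_n$ is generated by $s_1,\dots,s_{n-1}$ and $\bar s=s_0s_1s_0$. Its longest element is $-s_0^n$ and has length $n^2-n$.

In both types we let $x_a(t)$ be the position of $a$ after a fraction $t$ of the word, divided by $n$. We define $\dev$ as in~\eqref{eq:dev}, averaging over all $2n$ elements.

\begin{thm}\label{BD}
Let $w$ be a random reduced word of the longest element of $B_n$ or of $D_n$. For every $\epsilon>0$ there is $c>0$ such that $\P(\dev(w)>\epsilon)\leq e^{-cn^2}$ for all large $n$.
\end{thm}

\begin{proof}[Proof for type $B$]
Suppose that $\{\dev>\epsilon\}$ has probability $e^{-o(n^2)}$ along a subsequence. The \emph{skeleton} of a word records where its zeros are and which element leaves position $1$ at each of them. There are at most $n^{3n}$ skeletons. So there is a set $\cE\subseteq\{\dev>\epsilon\}$ of $e^{-o(n^2)}f_{(n^n)}$ words with a common skeleton. Cut each word of $\cE$ at its zeros and after every $n$-th letter. This divides the non-zero letters into at most $2n$ blocks, whose lengths $m_j\leq n$ depend only on the skeleton.

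Given $w,w'\in\cE$, we form a sequence $g$ of adjacent transpositions of the $2n$ positions. For the $j$-th block, perform the $m_j$ exchanges of $w$ among the positive positions and the $m_j$ exchanges of $w'$ among the negative positions, interleaved in any way. For each zero, exchange the positions $-1$ and $1$. After each block and each zero, the positive positions are occupied as in $w$ and the negative ones as in $w'$. This follows by induction, because $w$ and $w'$ perform the same exchange at each zero. Hence $g$ reverses the order of the elements. Its length is $2(n^2-n)+n=\binom{2n}2$, so $g\in\cR_{2n}$ after relabelling.

The words $w,w'$ and the interleavings can be read off from $g$. By~\eqref{eq:count}, the number of networks obtained is
\begin{equation*}
\abs\cE^2\prod_j\binom{2m_j}{m_j}\geq\abs\cE^2\frac{4^{n^2-n}}{(2n+1)^{2n}}=e^{-o(n^2)}\abs{\cR_{2n}}.
\end{equation*}
By Corollary~\ref{transfer} we can choose them with $\dev(g)\to0$. We show that then $\dev(w)\to0$, which is a contradiction.

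Let $y_a$ be the scaled trajectories of $g$ and let $z_a$ be the points attaining $\dev(g)$. Fix $\theta>0$. For all but $o(n)$ of the elements $a\geq\theta n$, the trajectories $y_a$ and $y_{-a}$ are uniformly within $o(1)$ of $A=A_{z_a}$ and $\tilde A=A_{z_{-a}}$ respectively. Take such an $a$, and let $t_a$ be the time at which $x_a$ becomes negative. The positive positions of $w$ at time $t$ are occupied as those of $g$ at some time $t+O(1/n)$. Since $x_{-a}=-x_a$, we obtain
\begin{equation*}
x_a(t)=A(t)+o(1)\quad(t<t_a),\qquad x_a(t)=-\tilde A(t)+o(1)\quad(t\geq t_a).
\end{equation*}
In particular $A(t_a)$ and $\tilde A(t_a)$ are $o(1)$. Also $A(0)$ and $-\tilde A(0)$ are both $a/n+o(1)$. The identity
\begin{equation*}
A(0)=A(t_a)\cos\pi t_a-A(t_a+1/2)\sin\pi t_a
\end{equation*}
gives $\sin\pi t_a\geq\theta-o(1)$. Now $A+\tilde A$ is a linear combination of $\cos\pi t$ and $\sin\pi t$ that is $o(1)$ at $0$ and at $t_a$. It is therefore uniformly $o(1)$. Hence $x_a$ is uniformly close to $A$, and $x_{-a}$ to $\tilde A$. As $\theta$ was arbitrary, $\dev(w)\to0$.
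\end{proof}

\begin{proof}[Proof for type $D$]
Let $\cR^B$ and $\cR^D$ be the two sets of reduced words. Conjugation by $s_0$ interchanges $s_1$ and $\bar s$ and fixes $s_2,\dots,s_{n-1}$. Moving all zeros of a word in $\cR^B$ to its end and deleting them therefore gives a word in $\cR^D$. The original word is determined by this word and the places of the zeros. So $\abs{\cR^B}\leq n^{2n}\abs{\cR^D}$.

Conversely, let $w\in\cR^D$. A position changes sign only under $\bar s$, and its absolute value then passes between $1$ and $2$. The element $1$ starts in position $1$, and every $a\geq2$ ends in position $-a$. Thus for each $a\in[n]$ there is a first moment at which $a$ is in position $\pm1$. Insert $s_0$ at each of these $n$ moments and replace every $\bar s$ by $s_1$. The absolute values of the positions evolve as before, and now the position of each element changes sign exactly once. The new word $\phi(w)$ has product $-\id$ and length $n^2$, so it lies in $\cR^B$.

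Each word of $\cR^B$ contains $s_1$ at most $4n^{3/2}$ times. To see this, follow the element in position $1$. The letters $s_0$ decrease it by $n(n+1)$ in total, so the letters $s_1$, each of which increases it, do so by at most $2n^2$ in total. Hence at most $2n^{3/2}$ of these increments exceed $\sqrt n$. No pair of elements is exchanged twice, so at most $2n^{3/2}$ of the increments are $\leq\sqrt n$. It follows that the fibres of $\phi$ have size at most $2^{4n^{3/2}}$, and for every $\cE\subseteq\cR^D$,
\begin{equation*}
\frac{\abs\cE}{\abs{\cR^D}}\leq e^{O(n^{3/2})}\frac{\abs{\phi(\cE)}}{\abs{\cR^B}}.
\end{equation*}

By the result for type $B$, it remains to show that $\dev(\phi(w))\to0$ implies $\dev(w)\to0$. Fix $\theta>0$. Let $\abs a\geq\theta n$, and suppose that the trajectory of $a$ in $\phi(w)$ is within $o(1)$ of $A_z$. Its trajectory $x_a$ in $w$ then satisfies $\abs{x_a}=\abs{A_z}+o(1)$, and it can change sign only when $\abs{A_z}=o(1)$. Since $\abs{A_z(0)}=\abs{A_z(1)}\geq\theta-o(1)$, all sign changes occur within $o(1)$ of the unique zero of $A_z$ in $[0,1]$. The signs of $x_a$ and $A_z$ agree at the times $0$ and $1$, so $\norm{x_a-A_z}=o(1)$.
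\end{proof}

In type $B$ we can remove the exceptional trajectories. As in~\cite{Dau}, the idea is that the many regular trajectories confine the remaining ones, once a bound on the speed is known. Since $-\id$ is central, cyclic rotation of words permutes $\cR^B$. Repeating a word periodically extends its trajectories to $\R$, with $x_a(t+1)=-x_a(t)$. Any two elements are exchanged exactly once per unit of time.

We use Kra\'skiewicz insertion~\cite{Kra89,Lam}. It is a bijection from $\cR^B$ to the shifted standard tableaux of shape $(2n-1,2n-3,\dots,1)$. The number of entries at most $k$ in the first row equals the maximal length of a subsequence of $w_1\dots w_k$ that first strictly decreases and then strictly increases.

\begin{lem}\label{speed}
For every $\theta<1$ there is $\eta>0$ such that, with probability tending to $1$, no trajectory of a random word in $\cR^B$ visits both $[-1,-1+\eta]$ and $[1-\eta,1]$ within a time interval of length $\theta$.
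\end{lem}

\begin{proof}
Such a passage yields a subsequence of the above kind of length at least $j=\floor{2(1-\eta)n}-1$. Fix $\theta'\in(\theta,1)$. Modulo $1$, every interval of length $\theta$ lies in one of finitely many intervals of length $\theta'$. By invariance under rotation, it suffices to show that a random tableau $T$ of shape $(2n-1,\dots,3,1)$ has $T(1,j)>\theta'n^2$ with probability tending to $1$.

For any shape, a random standard tableau is obtained by ranking the entries of a uniformly random increasing filling with numbers from $[0,1]$. The sorted entries are distributed as the order statistics of independent uniform variables. So the filling and the tableau divided by its size differ uniformly by $o(1)$ in probability.

The cells of our shape in the columns $n,n+1,\dots$ form an ordinary staircase $(n,\dots,2,1)$, and every cell to the right of or below one of them is again one of them. Compare the restriction of the random filling to these cells with a uniform increasing filling of the staircase. The density of the former with respect to the latter is proportional to the volume of admissible fillings of the other cells, which is an increasing function. The increasing fillings of the staircase form a sublattice of a cube. By the FKG inequality~\cite{KR}, the restricted filling therefore stochastically dominates the uniform one.

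In a random standard tableau of staircase shape, the entry in the cell $(1,un+O(1))$ divided by the size converges in probability to $1-\sqrt{1-u^2}$, for $0<u<1$, see~\cite{AHRV,PR}. Our cell has $u=1-2\eta$, and the limit exceeds $\theta'$ if $\eta$ is small.
\end{proof}

\begin{thm}\label{uniformB}
For a random reduced word of the longest element of $B_n$,
\begin{equation*}
\max_a\min_{z\in\D}\norm{x_a-A_z}\to0\qquad\text{in probability as }n\to\infty.
\end{equation*}
\end{thm}

\begin{proof}
Suppose not. By Theorem~\ref{BD} and Lemma~\ref{speed} there is a sequence of words with $n\to\infty$ and $\dev\to0$ that, for each $\theta<1$, eventually satisfies the conclusion of Lemma~\ref{speed}, and in which some trajectory $x$ stays at distance at least $\epsilon>0$ from all $A_z$. Since $\Arch$ has full support in $\D$, every $A_z$ is a uniform limit of trajectories, and this remains true after shifting time. We rotate the words so that $x$ becomes positive at time $0$.

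Along a subsequence, the closed graphs of $x$ over $[0,1]$ converge in the Hausdorff metric to a set $G\subseteq[0,1]^2$. It contains $(0,0)$, $(1,0)$ and a point over every $t$, and it is not the graph of any $A_z$. Since two elements are exchanged only once, three points of $G$ at distinct times cannot lie alternately strictly above and strictly below a curve $A_z$.

Suppose that $z$ is interior to $\D$ and that $A_z$ passes through points of $G$ at times $t_1,t_2$ with $0<\abs{t_1-t_2}<1$. Small changes of $z$ move $A_z(t_1)$ and $A_z(t_2)$ up or down independently. A point of $G$ off this curve at any third time would thus produce a forbidden alternation. So $G$ agrees with the graph of $A_z$ at all other times. Repeating the argument with two other times shows that $G$ is this graph, which was excluded.

If $G$ contained a point $(t,y)$ with $y<\sin\pi t$, the last paragraph would apply to $z=(0,y/\sin\pi t)$ and the times $0$ and $t$. Hence $G$ lies weakly above the graph of $\sin\pi t$. In particular $x(1/2)\to1$, so $x(-1/2)$ and $x(3/2)$ tend to $-1$. Moreover $G$ contains a point $(t,y)$ with $y>\sin\pi t$.

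Assume $t<1/2$; the case $t>1/2$ is symmetric. Choose $s\in(t,1/2)$ with $\cos\pi(t-s)<y$, and take trajectories converging to the curve $\cos\pi(\,\cdot-s)$. For large $n$ the trajectory $x$ is below them at time $0$ and above them at a time $t+o(1)$. It then stays above them until time $1$, so $x(s)\to1$. Thus $x$ passes from $-1+o(1)$ to $1-o(1)$ in time $s+1/2<1$, contrary to the conclusion of Lemma~\ref{speed}.
\end{proof}

This is the great circle theorem in type $B$. Indeed, let $\xi(t)\in\R^n$ list the positions of $1,\dots,n$ at time $t$. By Theorem~\ref{uniformB}, $\xi(t)$ differs from $\xi(0)\cos\pi t+\xi(1/2)\sin\pi t$ by $o(n)$ in the maximum norm, uniformly in $t$. The vectors $\xi(0)$ and $\xi(1/2)$ have equal length, and their inner product is $o(n^3)$ by Theorem~\ref{BD}. They can therefore be made orthogonal, with unchanged lengths, by changing each coordinate by $o(n)$.

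\section{Involution words}\label{S:inv}

For an involution $\iota\in\S_n$ put $\iota\rtimes s_i=\iota s_i$ if $\iota$ commutes with $s_i$, and $\iota\rtimes s_i=s_i\iota s_i$ otherwise. Given $\iota_0$, a word $w=w_1\dots w_L$ defines involutions $\iota_k=\iota_{k-1}\rtimes s_{w_k}$. The shortest words with $\iota_L=w_0$ are the \emph{involution words} of $w_0$ if $\iota_0=\id$. They are the \emph{fixed-point-free involution words} of $w_0$ if $n$ is even and $\iota_0=s_1s_3\cdots s_{n-1}$.

We take the following facts from Hamaker, Marberg and Pawlowski~\cite{HMP}. Along such a word the length of $\iota_k$ grows by $1$ at a commuting step and by $2$ at any other step. The words have length $L=\binom p2+\binom q2$, and their number is
\begin{equation}\label{eq:invcount}
\binom{L}{\binom p2}\abs{\cR_p}\abs{\cR_q},
\end{equation}
where $p=\lceil(n+1)/2\rceil$ and $q=\floor{(n+1)/2}$ in the first case, and $p=q=n/2$ in the second.

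Since $L=N/2+O(n)$, these words are half as long as a sorting network. Accordingly we define $\dev'(w)$ by~\eqref{eq:dev} with $A_z(t/2)$ in place of $A_z(t)$.

\begin{thm}\label{inv}
Let $w$ be a random involution word, or a random fixed-point-free involution word, of $w_0\in\S_n$. For all $\epsilon>0$ and $t\in[0,1]$ there is $c>0$ such that, for all large $n$,
\begin{equation*}
\P\big(\dev'(w)>\epsilon\big)\leq e^{-cn^2}\qquad\text{and}\qquad
\P\big(\dist(\mu_{\iota_{\floor{tL}}},\Arch_t)>\epsilon\big)\leq e^{-cn^2}.
\end{equation*}
\end{thm}

\begin{proof}
Let $w^\flat$ be obtained by deleting the letters of the commuting steps from $w$, reversing the result, and appending a fixed reduced word of $\iota_0$. By the definition of $\rtimes$ and the growth of the lengths, $w^\flat w$ is a sorting network. In particular $w^\flat$ has length $N-L$. Only $O(n)$ letters are deleted, so the fibres of $w\mapsto w^\flat$ have size $e^{O(n\log n)}$.

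Suppose that $\{\dev'>\epsilon\}$ has probability $e^{-o(n^2)}$ along a subsequence. By~\eqref{eq:count}, the number~\eqref{eq:invcount} equals $\abs{\cR_n}^{1/2}e^{O(n\log n)}$. The ordinary product $s_{w_1}\cdots s_{w_L}$ takes at most $n!$ values. So there is a set $\cE\subseteq\{\dev'>\epsilon\}$ of $e^{-o(n^2)}\abs{\cR_n}^{1/2}$ words with the same product. For $v,w\in\cE$ the word $v^\flat w$ has the same length and product as $v^\flat v$, and is thus a sorting network. We obtain $e^{-o(n^2)}\abs{\cR_n}$ networks in this way, and by Corollary~\ref{transfer} we can choose them with $\dev(v^\flat w)\to0$. The word $w$ occupies the times from $1/2+o(1)$ to $1$ in $v^\flat w$. Shifting time by $1/2$ rotates the parameters $z_a$ and preserves $\Arch$. Hence $\dev'(w)\to0$, a contradiction. This proves the first bound.

For the second bound it suffices to show that $\dev'(w)\to0$ implies $\mu_{\iota_k}\to\Arch_t$, where $k=\floor{tL}$. We have $\iota_k=\sigma_k^{-1}\star\iota_0\star\sigma_k$, where $\star$ is the Demazure product. With $H_\sigma(a,m)=a-F_\sigma(a,m)$, this product is given by Tiskin's formula~\cite{Tis}
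\begin{equation*}
H_{\sigma\star\rho}(a,m)=\min_{0\leq j\leq n}\big(H_\sigma(a,j)+H_\rho(j,m)\big).
\end{equation*}
Consequently, if $\mu_\sigma$ and $\mu_\rho$ converge, then $\mu_{\sigma\star\rho}$ converges to a measure that depends only on the two limits. The measures $\mu_{\iota_0}$ and $\mu_{\id}$ have the same limit. Both $\mu_{\sigma_k}$ and $\mu_{\sigma_k^{-1}}$ tend to $\Arch_{t/2}$, which is symmetric in its two coordinates. So it remains to find the limit of one Demazure product of two factors tending to $\Arch_{t/2}$. The permutation at time $t$ of a random sorting network is such a product, by stationarity and Theorem~\ref{dauvergne}, and its limit is $\Arch_t$.
\end{proof}

The identity for the measures $\Arch_t$ used in the last step is also proved directly by Presniakov and Tiskin~\cite{PT}.

\begin{prob}
Does the analogue of Theorem~\ref{uniformB} hold in type $D$ and for involution words?
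\end{prob}

\end{document}
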